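\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}

\title[The Almost Mathieu Operator on the Transition Line]{The Spectral Type of the Almost Mathieu Operator on the Transition Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

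\begin{abstract}
For almost every phase, the supercritical almost Mathieu operator passes from singular continuous to pure point spectrum as the coupling $\lambda$ crosses $\me^{\beta(\alpha)}$. Both spectral types are known to occur on the line $\lambda=\me^{\beta(\alpha)}$. We determine which one occurs for each frequency. Let $q_n$ be the continued fraction denominators of $\alpha$, and put $r_n=q_{n+1}q_n^{-1}\lambda^{-q_n}$. For every $\lambda>1$ and every irrational $\alpha$, the spectrum is pure point for almost every phase if $\sum r_n<\infty$, and it is purely singular continuous for almost every phase otherwise. Eigenvalues occur for at least one phase if and only if $\sum r_n^2<\infty$. Both statements come from an explicit criterion that decides the spectral type at each Diophantine phase. The main step is an asymptotic formula, including the constant, for the tunneling amplitude of an eigenfunction across a distance $q_n$. It is obtained by regrouping the dual cocycle into blocks of length $q_n$.
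\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Setting and Motivation}
This paper concerns the almost Mathieu operator
\begin{equation}
[H_\theta u]_k=u_{k+1}+u_{k-1}+V_ku_k,\qquad V_k=2\lambda\cos 2\pi(\theta+k\alpha),
\end{equation}
in $\ell^2(\Z)$, with coupling $\lambda>0$, irrational frequency $\alpha$, and phase $\theta\in\T=\R/\Z$. The problem of finding its spectral type goes back to Aubry and Andr\'e \cite{AA}. For almost every phase, the spectrum is purely absolutely continuous if $\lambda<1$ \cite{AD} and purely singular continuous if $\lambda=1$; see \cite{J21} and its references.

From now on, $\lambda>1$. Here the answer depends on the arithmetic of $\alpha$. There are no eigenvalues for sufficiently Liouville frequencies \cite{Gordon, AS}, whereas Diophantine frequencies give localization for almost every phase \cite{J99}. Let $p_n/q_n$ be the convergents of $\alpha$, and set
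\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}.
\]
Jitomirskaya \cite{J95} conjectured that the transition takes place at $\lambda=\me^{\beta(\alpha)}$. After progress in \cite{AJ}, Avila, You, and Zhou \cite{AYZ} proved singular continuous spectrum for $1<\lambda<\me^{\beta(\alpha)}$ and localization at almost every phase for $\lambda>\me^{\beta(\alpha)}$; see also \cite{JK}. Jitomirskaya and Liu \cite{JL} proved the second statement at every Diophantine phase. For completely resonant phases, the threshold is $\me^{2\beta(\alpha)}$ instead \cite{Liu}.

These results leave open the transition line $\lambda=\me^{\beta(\alpha)}$. The closest earlier work is that of Avila, Jitomirskaya, and Zhou \cite{AJZ}. They showed that singular continuous spectrum and almost sure pure point spectrum each occur for a dense set of frequencies on this line, so that $\beta(\alpha)$ does not determine the outcome. We are not aware of an earlier criterion that does. The difficulty is that the usual estimates lose factors of size $\me^{o(q_n)}$, and on the line such factors decide the answer.

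We start from two devices in the work of Damanik, Fillman, and Gohlke \cite{DFG} on product systems with a periodic factor. In \cite[Section~4]{DFG}, they regroup a quasi-periodic cocycle into blocks whose length is the period, and they control a block through its leading Fourier coefficient at complex phase. In \cite[Section~3.2]{DFG}, they apply the Cayley--Hamilton theorem to blocks centered at the origin. They then exclude eigenvalues by adding the squares of the resulting lower bounds over all scales, which allows the individual bounds to tend to zero.

We use both devices, with the approximate period $q_n$ in place of a true period and with the Aubry dual cocycle in place of the original one. The leading coefficient of a dual block has modulus exactly $\lambda^{-q_n}$. The other terms, which we know only up to factors $\me^{o(q_n)}$, act at short range and cancel when two sites at distance $q_n$ are compared.

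\subsection{Main Results}
Define
\begin{equation}
r_n=\frac{q_{n+1}}{q_n\lambda^{q_n}}.
\end{equation}
If $a_n$ are the partial quotients of $\alpha$, then $r_n$ differs from $a_{n+1}\lambda^{-q_n}$ by at most $\lambda^{-q_n}$. Our first result completes the almost sure phase diagram.

\begin{theorem}\label{t:main}
Let $\lambda>1$, and let $\alpha$ be irrational.
\begin{enumerate}
\item[{\rm(a)}] If $\sum r_n<\infty$, then $H_\theta$ has pure point spectrum for almost every $\theta$.
\item[{\rm(b)}] If $\sum r_n=\infty$ and $\sum r_n^2<\infty$, then $H_\theta$ has purely singular continuous spectrum for almost every $\theta$. However, it has pure point spectrum for a set of $\theta$ of Hausdorff dimension one.
\item[{\rm(c)}] If $\sum r_n^2=\infty$, then $H_\theta$ has purely singular continuous spectrum for every $\theta$.
\end{enumerate}
\end{theorem}

The region $\lambda>\me^{\beta(\alpha)}$ belongs to case (a), and the region $\lambda<\me^{\beta(\alpha)}$ belongs to case (c). All three cases occur on the line; see Example~\ref{ex:power}.

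Theorem~\ref{t:main} will be deduced from a statement about individual phases. Write $\|x\|$ for the distance from $x$ to $\Z$. A phase $\theta$ is \emph{$\alpha$-Diophantine} if there are $\kappa,\tau>0$ with
\begin{equation}\label{eq:dio}
\|2\theta+k\alpha\|\geq\kappa(1+|k|)^{-\tau}\quad\text{for all }k\in\Z.
\end{equation}
The remaining phases form a set of Hausdorff dimension zero. Put
\[
s_n=|\sin 2\pi q_n\theta|,\qquad \rho_n=r_n/s_n\in(0,\infty],\qquad \cR=\{n:r_n\geq \me^{-\sqrt{q_n}}\},
\]
and
\begin{equation}
\mathcal S(\theta)=\sum_{n\in\cR}\min\{1,\rho_n^2\}.
\end{equation}

\begin{theorem}\label{t:arith}
Let $\lambda>1$, and let $\alpha$ be irrational.
\begin{enumerate}
\item[{\rm(a)}] If $\mathcal S(\theta)=\infty$, then $H_\theta$ has purely singular continuous spectrum.
\item[{\rm(b)}] If $\mathcal S(\theta)<\infty$ and $\theta$ is $\alpha$-Diophantine, then $H_\theta$ has pure point spectrum.
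\end{enumerate}
\end{theorem}

Some restriction on the phase is needed in (b), since a generic phase admits no eigenvalues \cite{JS}. We make no claim about non-Diophantine phases with $\mathcal S(\theta)<\infty$.

The numbers $\rho_n$ enter because they are, up to a constant, the tunneling amplitudes of every eigenfunction.

\begin{theorem}\label{t:tunnel}
Let $\lambda>1$, let $\alpha$ be irrational, and let $\theta$ be arbitrary. If $u\in\ell^2(\Z)$ is an eigenfunction of $H_\theta$ and $u_k\neq0$, then
\begin{equation}\label{eq:tunnel}
s_n|u_{k+q_n}|=(1+o(1))\,\frac{r_n}{4\pi}\,|u_k|\qquad\text{as }n\to\infty\text{ in }\cR.
\end{equation}
\end{theorem}

Several other ingredients have well-known sources. The near constancy of the block trace is a version of Chambers' formula \cite{Chambers}. An effective Harper equation at scale $q_n$ is familiar from semiclassical renormalization \cite{HS}. Wronskians of a solution and its reflection or translate are used in \cite{JS, JL}. The interpolation argument in Section~\ref{ss:peaks} is the method of \cite{J99}, with the division into resonant and nonresonant sites from \cite{AJ, JL}. Averaging generalized eigenfunctions against a spectral measure along a sparse sequence follows an idea of \cite{LS}.

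Section~\ref{s:prelim} collects the facts that we quote. Section~\ref{s:blocks} develops the block identity and proves Theorems~\ref{t:tunnel} and \ref{t:arith}(a). Section~\ref{s:pp} proves Theorems~\ref{t:arith}(b) and \ref{t:main}. Two arithmetic lemmas are placed in the appendix.

\section{Preliminaries}\label{s:prelim}

\subsection{Continued Fractions}
Let $\delta_n=\|q_n\alpha\|$. For $n\geq1$, one has $q_{n+2}\geq2q_n$ and
\begin{equation}\label{eq:cf}
\frac1{q_{n+1}+q_n}<\delta_n<\frac1{q_{n+1}},\qquad \|k\alpha\|\geq\delta_n\quad\text{for }0<|k|<q_{n+1};
\end{equation}
see \cite{Khinchin}. Since $|k\alpha-kp_n/q_n|=|k|\delta_n/q_n$, it follows that
\begin{equation}\label{eq:nonmult}
\|k\alpha\|\geq\frac1{2q_n}\quad\text{if }|k|\leq \frac{q_{n+1}}2\text{ and }q_n\nmid k.
\end{equation}

We fix the following constants, which depend only on $\lambda$:
\begin{equation}
L=\log\lambda,\qquad K=4\lambda+4,\qquad \eta=\frac L{1200},\qquad \zeta=\frac{\eta}{2\log K},\qquad \sigma=\frac{\zeta L}4 .
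\end{equation}
Note that $\zeta<1/5$ and $\sigma<\eta/8$. Let
\[
\cN=\{n:q_{n+1}\geq\me^{2\eta q_n}\},\qquad \Lambda_n=q_{n+1}\me^{-\eta q_n}.
\]
All but finitely many elements of $\cR$ lie in $\cN$. For $n\in\cN$, we have $\delta_n\leq\me^{-2\eta q_n}$ and $\Lambda_n\geq\me^{\eta q_n}$.

When $n$ is fixed, we write $q,\delta,s,\rho$ for $q_n,\delta_n,s_n,\rho_n$. Constants $C$, and the meaning of ``large'', may depend on the operator and on the solution under consideration, but $C$ never depends on $n$. Define
\[
G(k)=2\cos2\pi q(\theta+k\alpha)-2\cos2\pi q\theta .
\]
Since $q\alpha\equiv\pm\delta$ modulo one, we have $|G(k)|=4|\sin(\pi k\delta)\sin(2\pi q\theta\pm\pi k\delta)|$. Therefore,
\begin{equation}\label{eq:G}
|G(k)|=4\pi|k|\delta\,\big(s+O(|k|\delta)\big)\quad\text{for }|k|\delta\leq1.
\end{equation}

\begin{lemma}\label{l:dio}
Assume \eqref{eq:dio}. For large $n\in\cN$, we have $s\geq q^{-\tau}$, and $\|2\theta+k\alpha\|\geq\frac\kappa2q^{-\tau}$ for all $|k|\leq\me^{\eta q}$.
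\end{lemma}

\begin{proof}
For $0\leq k<q$, we have $\|2\theta+k\alpha\|\geq\kappa q^{-\tau}$. Adding $jq$ to $k$, with $|j|\leq\me^{\eta q}$, changes the left-hand side by at most $\me^{-\eta q}$. This gives the second claim. Every multiple of $1/q$ lies within $\delta$ of some $-k\alpha$ with $0\leq k<q$, modulo one. Hence $s\geq2\|2q\theta\|\geq2q(\kappa q^{-\tau}-\delta)\geq q^{-\tau}$.
\end{proof}

\subsection{Cocycles and Duality}
The spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$, and $\Sigma\subseteq[-2\lambda-2,2\lambda+2]$. For $E\in\R$, the \emph{dual cocycle} and its blocks are
\begin{equation}
A(x)=\begin{bmatrix}\lambda^{-1}(E-2\cos2\pi x)&-1\\1&0\end{bmatrix},\qquad A^j(x)=A(x+(j-1)\alpha)\cdots A(x).
\end{equation}
For a finite interval $J\subseteq\Z$, let $D_J$ be the determinant of the restriction of $H_\theta-E$ to $J$, with $D_\varnothing=1$.

\begin{fact}\label{f:growth}
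The operator $H_\theta$ has no absolutely continuous spectrum for any $\theta$. For $E\in\Sigma$ and $\varepsilon>0$, there is $C$ such that
\begin{enumerate}
\item[{\rm(a)}] $|D_J|\leq C\me^{(L+\varepsilon)|J|}$ for all $\theta$ and $J$;
\item[{\rm(b)}] $\|A^j(z)\|\leq C\me^{\varepsilon j}$ for all $j\geq0$ and $|\operatorname{Im}z|\leq L/2\pi$.
\end{enumerate}
\end{fact}

These statements are standard, and we recall their origin. The Lyapunov exponent of the almost Mathieu operator equals $\max\{0,\log\lambda\}$ on the spectrum, for every coupling and every irrational frequency \cite{BJ}. By \cite{LS}, its positivity excludes absolutely continuous spectrum at every phase. If $E\in\Sigma$, then $E/\lambda$ lies in the spectrum at coupling $1/\lambda$, by Aubry duality. The Lyapunov exponent of $A(\cdot+\mathrm iy)$ is then $\max\{0,2\pi|y|-L\}$ \cite[Appendix~A]{Avila}. For a continuous cocycle over an irrational rotation, the Lyapunov exponent bounds the growth rate from above uniformly in the phase \cite{Furman}. This gives (a), since $\pm D_J$ is an entry of a transfer matrix. It also gives (b) on the two boundary lines of the strip, and the maximum principle does the rest.

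\subsection{Generalized Eigenfunctions}
By a \emph{tempered solution} at energy $E$, we mean a nonzero real sequence with $H_\theta u=Eu$ and $|u_k|\leq M(1+|k|)$ for some $M$. Let $\mu_{kl}$ be the spectral measure of $H_\theta$ associated with the $k$th and $l$th standard basis vectors. The first two basis vectors, $k=0,1$, form a cyclic pair, so every $\mu_{kl}$ is absolutely continuous with respect to $\mu=\mu_{00}+\mu_{11}$.

\begin{lemma}\label{l:gef}
There is a measurable family $u(E)$, defined for $\mu$-almost every $E$, of tempered solutions with $\int u_k(E)^2\,d\mu(E)\leq1$ for every $k$.
\end{lemma}

\begin{proof}
For $\mu$-almost every $E$, the densities $m_{kl}=d\mu_{kl}/d\mu$ form a real positive semidefinite kernel. This kernel solves the eigenvalue equation in $k$ and satisfies $m_{00}+m_{11}=1$. Take the first $l\in\{0,1\}$ with $m_{ll}\geq1/2$, and put $u_k=m_{kl}/\sqrt{m_{ll}}$. Then $u\neq0$ and $u_k^2\leq m_{kk}$, which gives the integral bound. Consequently, $\sum_k(1+|k|)^{-2}u_k^2$ is integrable, and hence finite almost everywhere.
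\end{proof}

\section{Blocks and Tunneling}\label{s:blocks}

\subsection{The Block Identity}
Write $\chi(x)=\me^{2\pi\mathrm ix}$. The next result turns the Cayley--Hamilton identity for a dual block into an equation linking the sites $k-q$, $k$, and $k+q$.

\begin{prop}\label{p:block}
Fix $\theta$ and $E\in\Sigma$. For each $n\geq2$, there are numbers $t_0$, $t$, and $b_l,b_l'$ {\rm(}$|l|\leq q${\rm)} such that every solution of $H_\theta u=Eu$ satisfies
\begin{equation}\label{eq:block}
\big(2\cos2\pi q(\theta+k\alpha)-t_0\big)u_k=t\,u_{k-q}+\bar t\,u_{k+q}+\sum_{|l|\leq q}\big(b_l+b_l'\chi(-k\alpha)\big)u_{k-l}
\end{equation}
for all $k\in\Z$. Moreover, $|t|=\lambda^{-q}$, and for each $\varepsilon>0$,
\begin{equation}\label{eq:bl}
|b_l|+|b_l'|\leq C_\varepsilon\,\delta\,\me^{\varepsilon q}\lambda^{-|l|}.
\end{equation}
\end{prop}

\begin{proof}
Call a trigonometric polynomial \emph{small} if it is bounded by $C_\varepsilon\delta\me^{\varepsilon q}$ on the strip $|\operatorname{Im}z|\leq L/2\pi$, for each $\varepsilon>0$. Its $l$th Fourier coefficient then obeys the bound in \eqref{eq:bl}. Since $\varepsilon$ is arbitrary, powers of $q$ may be absorbed in these bounds.

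Expand $\tr A^q(x)=\sum_{|l|\leq q}t_l\chi(lx)$. The only contribution to $t_q$ comes from the product of the upper left entries. Thus $t:=t_q$ has modulus $\lambda^{-q}$, and $t_{-q}=\bar t$. By cyclicity of the trace,
\[
\tr A^q(z+\alpha)-\tr A^q(z)=\tr\big[(A(z+q\alpha)-A(z))A^{q-1}(z+\alpha)\big].
\]
This is small by Fact~\ref{f:growth}(b). Its $l$th coefficient is $(\chi(l\alpha)-1)t_l$. For $0<|l|<q$, \eqref{eq:cf} gives $|\chi(l\alpha)-1|\geq4\delta_{n-1}\geq2/q$. Hence these $t_l$ obey the bound in \eqref{eq:bl}.

Next, let $B(x)=A^q(x-q\alpha)^{-1}-A^q(x)^{-1}$. The inverse of a matrix of determinant one is its adjugate. So the entries of $B$ are, up to sign, those of $A^q(x-q\alpha)-A^q(x)$. They have degree at most $q$, and they are small by telescoping and Fact~\ref{f:growth}(b).

Given a solution $u$, form the formal trigonometric series
\[
v_j=\sum_{k\in\Z}u_k\,\chi\big(j(\theta+k\alpha)\big)\,\chi(kx),\qquad j\in\Z.
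\]
We will only multiply these by trigonometric polynomials, so no convergence is required. Comparing coefficients shows that
\[
\lambda(v_{j+1}+v_{j-1})+2\cos2\pi(x+j\alpha)\,v_j=Ev_j .
\]
Thus $\Psi_j=(v_j,v_{j-1})^\top$ satisfies $\Psi_q=A^q(x)\Psi_0$ and $\Psi_{-q}=A^q(x-q\alpha)^{-1}\Psi_0$. By the Cayley--Hamilton theorem,
\[
\Psi_q+\Psi_{-q}=\big(\tr A^q(x)\big)\Psi_0+B(x)\Psi_0 .
\]
The first component reads $v_q+v_{-q}=(\tr A^q+B_{11})v_0+B_{12}v_{-1}$. The coefficient of $\chi(kx)$ in this identity is \eqref{eq:block}, with
\[
b_l=\widehat{B_{11}}(l)+t_l\mathbf 1_{0<|l|<q},\qquad b_l'=\widehat{B_{12}}(l)\,\chi(l\alpha-\theta).\qedhere
\]
\end{proof}

\subsection{Comparison of Translates}
The sum in \eqref{eq:block} cannot be discarded, because the bound \eqref{eq:bl} exceeds $\lambda^{-q}$ on the transition line. We remove it by comparing the equations at $0$ and at $jq$. For a solution $u$, put
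\[
W^j_k=u_{k+jq+1}u_k-u_{k+jq}u_{k+1}.
\]
The eigenvalue equation gives
\begin{equation}\label{eq:wr}
W^j_k-W^j_{k-1}=(V_k-V_{k+jq})u_ku_{k+jq},\qquad |V_k-V_{k+jq}|\leq4\pi\lambda|j|\delta .
\end{equation}

\begin{lemma}\label{l:compare}
Let $u$ be a tempered solution at $E\in\Sigma$ with $u_0=1$, and write $c_j=u_{jq}$. The following holds for large $n\in\cN$. If $0<|j|\leq\me^{\sigma q}$ and $|W^j_0|\leq\me^{-\eta q}$, then
\begin{equation}\label{eq:prop}
|u_{jq+k}-c_ju_k|\leq\me^{-\eta q/2}\quad\text{for }|k|\leq\zeta q,
\end{equation}
and
\begin{equation}\label{eq:ladder}
\big|G(jq)c_j-t(c_{j-1}-c_jc_{-1})-\bar t(c_{j+1}-c_jc_1)\big|\leq\delta\,\me^{-\sigma q}.
\end{equation}
\end{lemma}

\begin{proof}
Put $w_k=u_{jq+k}-c_ju_k$. Then $w_0=0$, $w_1=W_0^j$, and
\[
w_{k+1}+w_{k-1}+(V_k-E)w_k=(V_k-V_{k+jq})u_{jq+k}.
\]
For $|k|\leq q$, the right-hand side is bounded by $Cqj^2\delta\leq\me^{-\eta q}$. Since $|V_k-E|\leq K-2$, induction gives $|w_k|\leq K^{|k|}\me^{-\eta q}$ in this range. This proves \eqref{eq:prop}, by the choice of $\zeta$.

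Temperedness also gives $|w_k|\leq Cq^2\me^{\sigma q}$ for $|k|\leq q$. Use this for $|k|>\zeta q$, and recall that $\lambda^{-\zeta q}=\me^{-4\sigma q}$. We obtain
\[
\sum_{|l|\leq q}\lambda^{-|l|}|w_l|\leq C\me^{-\eta q/2}+Cq^2\me^{-3\sigma q}\leq Cq^2\me^{-3\sigma q}.
\]
Now take \eqref{eq:block} at $k=jq$, and subtract $c_j$ times \eqref{eq:block} at $k=0$. The number $t_0$ cancels, and the expression estimated in \eqref{eq:ladder} equals
\[
\sum_{|l|\leq q}(b_l+b_l')w_{-l}+\big(\chi(-jq\alpha)-1\big)\sum_{|l|\leq q}b_l'u_{jq-l}.
\]
Apply \eqref{eq:bl} with $\varepsilon=\sigma$. The first term is at most $Cq^2\delta\me^{-2\sigma q}$, and the second is at most $Cq\delta\me^{(3\sigma-2\eta)q}$. Their sum is less than $\delta\me^{-\sigma q}$ for large $n$.
\end{proof}

\subsection{Exclusion of Eigenvalues}

\begin{proof}[Proof of Theorem~\ref{t:tunnel}]
Eigenvalues are simple, so we may take $u$ real. For $n\in\cR$, we have $\delta\leq\lambda^{-q}\me^{\sqrt q}$. Hence, as $n\to\infty$ in $\cR$,
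\begin{equation}\label{eq:negl}
q\delta=o(r_n),\qquad \delta\me^{-\sigma q}=o(\lambda^{-q}),\qquad q\delta\lambda^q=\frac{\delta q_{n+1}}{r_n}=\frac{1+o(1)}{r_n}.
\end{equation}
Replacing $\theta$ by $\theta+k\alpha$ changes $s$ by $O(\delta)=o(r_n)$. We may therefore assume that $k=0$ and $u_0=1$.

Since $u\in\ell^2$, we have $W^1_k\to0$ as $k\to\infty$. Summing \eqref{eq:wr} gives $|W_0^1|\leq4\pi\lambda\delta\|u\|^2\leq\me^{-\eta q}$ for large $n$. Thus \eqref{eq:ladder} holds with $j=1$. In that inequality $c_0=1$, while $c_{-1}$, $c_1$, and $c_2$ tend to zero. It follows that
\[
|G(q)||u_q|=(1+o(1))\lambda^{-q}.
\]
By \eqref{eq:G} and \eqref{eq:negl}, this says that $4\pi(s+o(r_n))|u_q|=(1+o(1))r_n$. As $u$ is bounded, \eqref{eq:tunnel} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:arith}{\rm(a)}]
Suppose $u$ is an eigenfunction, and choose $k$ with $u_k\neq0$. By Theorem~\ref{t:tunnel}, $\rho_n\leq13|u_{k+q_n}|/|u_k|$ for large $n\in\cR$. Summing squares gives $\mathcal S(\theta)<\infty$. So there are no eigenvalues when $\mathcal S(\theta)=\infty$, and Fact~\ref{f:growth} excludes absolutely continuous spectrum.
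\end{proof}

\section{Pure Point Spectrum}\label{s:pp}

\subsection{Location of Peaks}\label{ss:peaks}
In this subsection, $\theta$ satisfies \eqref{eq:dio}, and $u$ is a tempered solution at $E\in\Sigma$. Put $\gamma=L/20=60\eta$.

\begin{definition}
A site $y$ is a \emph{peak} of $u$ if $|u_{y+l}|\leq\me^{\gamma|l|}|u_y|$ for all $l\in\Z$. The set of peaks is denoted by $\cP$.
\end{definition}

Note that $u$ does not vanish at a peak. For each $k$, the function $y\mapsto\me^{-\gamma|k-y|}|u_y|$ attains its maximum. By the triangle inequality, a maximizer is a peak. Hence $\cP\neq\varnothing$, and
\begin{equation}\label{eq:dom}
|u_k|\leq\max_{y\in\cP}\me^{-\gamma|k-y|}|u_y|\quad\text{for all }k.
\end{equation}
We assume in this subsection that $0\in\cP$.

\begin{lemma}\label{l:interp}
Let $x$ be large, let $q_m\leq x<q_{m+1}$, and suppose that $x\geq q_{m+1}\me^{-12\eta q_m}$. If $y\in\cP$ and $|y|>x$, then one of the following holds:
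\begin{enumerate}
\item[{\rm(i)}] $\|k\alpha\|\leq\me^{-12\eta x}$ for some $k$ with $|k-y|<x$;
\item[{\rm(ii)}] $\|2\theta+k\alpha\|\leq\me^{-12\eta x}$ for some $k$ with $|k|\leq3|y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose both fail. Put $\nu=\lfloor x/q_m\rfloor$ and $\ell=\nu q_m\in[x/2,x]$. Let $I_0\subseteq[-\ell/2,\ell/2]$ consist of $\ell$ consecutive integers, and let $I=I_0\cup(y+I_0)$. The $2\ell$ numbers $z_i=2\cos2\pi(\theta+i\alpha)$, $i\in I$, are distinct, because
\begin{equation}\label{eq:nodes}
|z_i-z_{i'}|=|2\sin\pi(i-i')\alpha|\cdot|2\sin\pi(2\theta+(i+i')\alpha)|.
\end{equation}

By reflection symmetry, $D_{[i-\ell+1,i+\ell-1]}$ is an even trigonometric polynomial in $\theta+i\alpha$. It therefore equals $Q(z_i)$, where $Q$ is a polynomial of degree $2\ell-1$ that does not depend on $i$. The leading coefficient of $Q$ is $\lambda^{2\ell-1}$.

For any interval $[a,b]$ and any site $y'\in[a,b]$, Cramer's rule gives
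\[
|D_{[a,b]}||u_{y'}|\leq|D_{[y'+1,b]}||u_{a-1}|+|D_{[a,y'-1]}||u_{b+1}|.
\]
Take $[a,b]=[i-\ell+1,i+\ell-1]$, and let $y'\in\{0,y\}$ be a peak with $|i-y'|\leq\ell/2$. Both $a-1$ and $b+1$ are within $3\ell/2$ of $y'$. By Fact~\ref{f:growth}(a) with $\varepsilon=\gamma$,
\[
|Q(z_i)|\leq C\me^{(L+2\gamma)3\ell/2}=C\lambda^{1.65\ell}\quad\text{for all }i\in I.
\]
Lagrange interpolation yields $\lambda^{2\ell-1}=\sum_{i\in I}Q(z_i)\prod_{i'\neq i}(z_i-z_{i'})^{-1}$. Hence, for large $x$, some $i\in I$ satisfies
\begin{equation}\label{eq:smallprod}
\prod_{i'\in I\setminus\{i\}}|z_i-z_{i'}|\leq\lambda^{-\ell/4}.
\end{equation}

By \eqref{eq:nodes}, this product splits into four products of sines. Each runs over $I_0$ or $y+I_0$, and two of them omit the factor $i'=i$. One omitted factor is $\sin0$. The other is at most $2$, and we restore it. Since $\nu/q_{m+1}\geq\me^{-12\eta q_m}/(2q_m)$, Lemma~\ref{l:sines} shows that each of the four full products, with its smallest factor removed, is at least $\me^{-24\eta\ell}$ for large $x$. One of the four smallest factors is the omitted $\sin0$. Each of the other three is at least $\me^{-12\eta x}\geq\me^{-24\eta\ell}$, because (i) and (ii) fail. So the product in \eqref{eq:smallprod} is at least $\frac12\me^{-168\eta\ell}=\frac12\lambda^{-0.14\ell}$, a contradiction.
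\end{proof}

\begin{prop}\label{p:peaks}
\begin{enumerate}
\item[{\rm(a)}] For all but finitely many $y\in\cP$, there is $n\in\cN$ with $\frac23q_n\leq|y|\leq\Lambda_n$.
\item[{\rm(b)}] For large $n\in\cN$, every $y\in\cP$ with $|y|\leq\me^{\sigma q}$ satisfies $\operatorname{dist}(y,q\Z)\leq\zeta q$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $|y|$ be large, put $x=|y|/2$, and let $q_m\leq x<q_{m+1}$. If $x<q_{m+1}\me^{-12\eta q_m}$, then $n=m$ works. Otherwise Lemma~\ref{l:interp} applies, and (ii) is excluded by \eqref{eq:dio}. So $\|k\alpha\|\leq\me^{-12\eta x}$ for some $k$ with $x<|k|<3x$. Choose $n$ with $q_n\leq|k|<q_{n+1}$. Then $q_n<3x=\frac32|y|$, and \eqref{eq:cf} gives $q_{n+1}\geq\frac12\me^{12\eta x}$. Hence $n\in\cN$ and $\Lambda_n\geq\frac12\me^{9\eta x}\geq|y|$.

(b) We may assume $|y|>x:=\zeta q$. If $q_m\leq x<q_{m+1}$, then $q_{m+1}\leq q$, so $x\geq\zeta q_{m+1}$. Thus Lemma~\ref{l:interp} applies for large $n$. Alternative (ii) is excluded by Lemma~\ref{l:dio}. The integer $k$ in (i) satisfies $|k|\leq q_{n+1}/2$ and $\|k\alpha\|<1/(2q)$. By \eqref{eq:nonmult}, it is a multiple of $q$.
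\end{proof}

\subsection{Square-Summability}
Suppose that $\theta$ satisfies \eqref{eq:dio} and $\mathcal S(\theta)<\infty$. For large $n\in\cN\setminus\cR$, Lemma~\ref{l:dio} gives $\rho\leq q^\tau\me^{-\sqrt q}$. After discarding finitely many elements of $\cN$, we therefore have
\begin{equation}\label{eq:rhosum}
\sum_{n\in\cN}\rho_n^2<\infty,\qquad r_n\leq\rho_n\leq1\quad\text{for }n\in\cN.
\end{equation}
Proposition~\ref{p:peaks} is unaffected by this change.

The next theorem says that a tempered solution is an eigenfunction unless it is too large at distance $q_n$ infinitely often.

\begin{theorem}\label{t:l2}
Assume \eqref{eq:dio} and $\mathcal S(\theta)<\infty$. Let $u$ be a tempered solution at $E\in\Sigma$. Suppose that, for each $k$,
\begin{equation}\label{eq:hyp}
\rho_n\big(|u_{k+q_n}|+|u_{k-q_n}|\big)\to0\quad\text{as }n\to\infty\text{ in }\cN.
\end{equation}
Then $u\in\ell^2(\Z)$.
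\end{theorem}

\begin{proof}
Replacing $\theta$ by $\theta+y\alpha$ preserves \eqref{eq:dio}, with a different $\kappa$. By Lemma~\ref{l:dio}, it changes $\rho_n$ by a factor $1+o(1)$ along $\cN$. We may thus assume that $0\in\cP$ and $u_0=1$. Throughout the proof, $n\in\cN$ is large.

For $|k|\leq2\Lambda_n$, we have $|k|\delta\leq2\me^{-\eta q}=o(s)$. Together with \eqref{eq:G} and \eqref{eq:cf}, this gives
\begin{equation}\label{eq:Glow}
|G(k)|\geq12|k|\delta s\quad\text{for }|k|\leq2\Lambda_n,\qquad\qquad \lambda^{-q}\leq2q\delta r_n .
\end{equation}

\emph{Step 1: Distant sites.} We claim that
\begin{equation}\label{eq:far}
|u_k|\leq C/|k|\quad\text{for }\me^{\sigma q}\leq|k|\leq\Lambda_n .
\end{equation}
Apply Proposition~\ref{p:block} with $\varepsilon=\sigma/4$. Since $\lambda^{-q}\leq2q\delta$, we have for every $k$
\[
|2\cos2\pi q(\theta+k\alpha)-t_0|\,|u_k|\leq Cq\delta\me^{\sigma q/4}\max_{|l|\leq q}|u_{k+l}|.
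\]
The case $k=0$ shows that $|2\cos2\pi q\theta-t_0|\leq Cq^2\delta\me^{\sigma q/4}$. Therefore,
\[
|G(k)||u_k|\leq Cq^2\delta\me^{\sigma q/4}\max_{|l|\leq q}|u_{k+l}|.
\]
Using \eqref{eq:Glow} and $s\geq q^{-\tau}$, we find
\[
|u_k|\leq|k|^{-1/2}\max_{|l|\leq q}|u_{k+l}|\quad\text{for }\tfrac12\me^{\sigma q}\leq|k|\leq2\Lambda_n .
\]
Four iterations of this inequality, followed by temperedness, prove \eqref{eq:far}.

\emph{Step 2: Wronskians.} By Proposition~\ref{p:peaks}(b), there is no peak in $[q/5,4q/5]$. Put $k_*=\lfloor q/2\rfloor$. For $k\in\{k_*,k_*+1\}$, \eqref{eq:dom} gives
\[
|u_k|\leq\sup_{l\geq q/4}\me^{-\gamma l}M(1+q+l)\leq\me^{-12\eta q}.
\]
Let $N=\lfloor\me^{\sigma q}\rfloor$ and $0<|j|\leq N$. Summing \eqref{eq:wr} from $1$ to $k_*$ yields
\[
|W_0^j|\leq Cq\,\me^{(\sigma-12\eta)q}+Cq^3j^2\delta\leq\me^{-\eta q}.
\]
Thus \eqref{eq:prop} and \eqref{eq:ladder} hold for all these $j$.

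\emph{Step 3: Multiples of $q$.} Note that $(N+1)q\leq\Lambda_n$. By \eqref{eq:Glow}, $\lambda^{-q}\leq\frac\rho6|G(jq)|$ for $0<|j|\leq N$. Dividing \eqref{eq:ladder} by $|G(jq)|$, we get
\[
|c_j|\leq\frac\rho6\big(|c_{j-1}|+|c_{j+1}|\big)+\frac\rho6\big(|c_1|+|c_{-1}|\big)|c_j|+\frac{q^\tau\me^{-\sigma q}}{|j|}.
\]
By \eqref{eq:hyp}, the middle term is at most $|c_j|/3$. Let $X^2=\sum_{0<|j|\leq N}c_j^2$. We have $c_0=1$, and $|c_{\pm(N+1)}|\leq1$ by \eqref{eq:far}. Taking $\ell^2$ norms gives
\[
\tfrac23X\leq\tfrac\rho3(X+2)+2q^\tau\me^{-\sigma q}.
\]
Since $\rho\leq1$, it follows that
\begin{equation}\label{eq:X}
X\leq2\rho+6q^\tau\me^{-\sigma q}.
\end{equation}

\emph{Step 4: Summation over scales.} Let $S_n$ be the sum of $u_y^2$ over all peaks with $\frac23q\leq|y|\leq\me^{\sigma q}$. By Proposition~\ref{p:peaks}(b), each of these peaks has the form $jq+k$ with $0<|j|\leq N$ and $|k|\leq\zeta q$. Hence \eqref{eq:prop} gives
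\begin{equation}\label{eq:Sn}
S_n\leq2X^2\sum_{|k|\leq\zeta q}u_k^2+4\me^{(\sigma-\eta)q}.
\end{equation}
Fix $n_0$ such that all the preceding estimates hold for $n\in\cN$ with $n\geq n_0$. From now on, we consider only these indices. By Proposition~\ref{p:peaks}(a) and \eqref{eq:far}, the peaks that are not counted in any $S_n$ have finite total mass $\sum u_y^2$. A peak with $|y|<q_n/2$ can be counted in $S_{n'}$ only if $n'<n$. Using \eqref{eq:dom}, and temperedness for the peaks with $|y|\geq q/2$, we obtain
\[
\sum_{|k|\leq\zeta q}u_k^2\leq\sum_{|k|\leq\zeta q}\sum_{y\in\cP}\me^{-2\gamma|k-y|}u_y^2\leq C\Big(1+\sum_{n'<n}S_{n'}\Big).
\]
Insert this and \eqref{eq:X} into \eqref{eq:Sn}. By \eqref{eq:rhosum}, the result has the form
\[
S_n\leq\varepsilon_n\Big(1+\sum_{n'<n}S_{n'}\Big)\quad\text{with}\quad\sum_n\varepsilon_n<\infty.
\]
Thus $1+\sum_nS_n\leq\prod_n(1+\varepsilon_n)<\infty$. It follows that $\sum_{y\in\cP}u_y^2<\infty$, and \eqref{eq:dom} gives $u\in\ell^2(\Z)$.
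\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:arith}{\rm(b)}]
Let $u(E)$ be the family from Lemma~\ref{l:gef}. For each $k$, \eqref{eq:rhosum} gives
\[
\int\sum_{n\in\cN}\rho_n^2\big(u_{k+q_n}(E)^2+u_{k-q_n}(E)^2\big)\,d\mu(E)\leq2\sum_{n\in\cN}\rho_n^2<\infty.
\]
So, for $\mu$-almost every $E$, condition \eqref{eq:hyp} holds for all $k$. By Theorem~\ref{t:l2}, $\mu$-almost every $E$ is an eigenvalue. There are only countably many eigenvalues, so $\mu$ is pure point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Almost every phase is $\alpha$-Diophantine. Parts (a) and (b) therefore follow from Theorem~\ref{t:arith} and Lemma~\ref{l:metric}. For (c), note that $\sum_{n\notin\cR}r_n^2<\infty$ and $\rho_n\geq r_n$. Hence $\mathcal S(\theta)\geq\sum_{n\in\cR}\min\{1,r_n^2\}=\infty$ for every $\theta$, and Theorem~\ref{t:arith}(a) applies.
\end{proof}

\subsection{Examples and Applications}

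\begin{example}\label{ex:power}
Fix $\lambda>1$ and $b\geq0$. Choose finitely many partial quotients of $\alpha$ freely, and then set $a_{n+1}=\lceil n^{-b}\lambda^{q_n}\rceil$. These frequencies are dense. They satisfy $r_n\sim n^{-b}$ and $\lambda=\me^{\beta(\alpha)}$. Cases (a), (b), and (c) of Theorem~\ref{t:main} correspond to $b>1$, to $\frac12<b\leq1$, and to $b\leq\frac12$, respectively. This recovers the two dense sets of frequencies in \cite{AJZ}, and it exhibits a third regime between them.
\end{example}

\begin{remark}
For $b>1$ in this example, the spectrum is almost surely pure point. Nevertheless, Theorem~\ref{t:tunnel} shows that every eigenfunction satisfies $|u_{k+q_n}|\geq cn^{-b}$ for large $n$, whenever $u_k\neq0$. Since $q_n$ grows like a tower of exponentials, no eigenfunction is bounded at infinity by a negative power of $\log|k|$.
\end{remark}

\appendix
\section{Arithmetic Lemmas}

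\subsection{Products of Sines}
We use \cite[Lemma~9.7]{AJ} in the following form. There is an absolute constant $C_0$ such that, for every $x\in\R$ and $m\geq2$, the product of $|2\sin\pi(x+i\alpha)|$ over $q_m$ consecutive integers $i$, with one smallest factor removed, is at least $q_m^{-C_0}$.

\begin{lemma}\label{l:sines}
Let $m\geq2$, and let $I$ consist of $\nu q_m$ consecutive integers, where $1\leq\nu\leq q_{m+1}/q_m$. For every $x\in\R$, the product of $|2\sin\pi(x+i\alpha)|$ over $i\in I$, with one smallest factor removed, is at least
\[
\left(\frac{\nu}{\me\,q_m^{C_0}\,q_{m+1}}\right)^{\nu}.
\]
\end{lemma}

\begin{proof}
Divide $I$ into $\nu$ blocks of length $q_m$, and set aside a smallest factor from each block. The other factors contribute at least $q_m^{-C_0\nu}$. By \eqref{eq:cf}, the $\nu$ points $x+i\alpha$ that were set aside are $\delta_m$-separated on $\T$. So the $j$th closest to $0$ is at distance at least $(j-1)\delta_m/2$ from it. Its factor is therefore at least $2(j-1)\delta_m\geq(j-1)/q_{m+1}$. The product of these bounds over $2\leq j\leq\nu$ is
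\[
\frac{(\nu-1)!}{q_{m+1}^{\nu-1}}\geq\left(\frac{\nu}{\me\,q_{m+1}}\right)^{\nu-1}\geq\left(\frac{\nu}{\me\,q_{m+1}}\right)^{\nu}.\qedhere
\]
\end{proof}

\subsection{Typical and Exceptional Phases}

\begin{lemma}\label{l:metric}
\begin{enumerate}
\item[{\rm(a)}] If $\sum r_n<\infty$, then $\mathcal S(\theta)<\infty$ for almost every $\theta$.
\item[{\rm(b)}] If $\sum r_n=\infty$, then $\mathcal S(\theta)=\infty$ for almost every $\theta$.
\item[{\rm(c)}] If $\sum r_n^2<\infty$, then the $\alpha$-Diophantine phases with $\mathcal S(\theta)<\infty$ form a set of Hausdorff dimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $s_n\geq2\|2q_n\theta\|$, we have $\int_\T\min\{1,\rho_n^2\}\,d\theta\leq2r_n$. Now sum over $n$.

(b) Let $B_n=\{\theta:\|2q_n\theta\|\leq r_n\}$. This set has measure $m_n=\min\{1,2r_n\}$, and $\rho_n\geq1/\pi$ on it. Since $\sum_{n\notin\cR}r_n<\infty$, we have $\sum_{n\in\cR}m_n=\infty$. The set $B_n$ is a union of $2q_n$ arcs, and $B_{n'}$ has period $1/(2q_{n'})$. Hence
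\[
|B_n\cap B_{n'}|\leq m_{n'}(m_n+q_n/q_{n'})\quad\text{for }n<n'.
\]
Also, $\sum_{n<n'}q_n\leq4q_{n'}$. It follows that the variance of each partial sum of $\sum_{n\in\cR}\mathbf 1_{B_n}$ is at most nine times its mean. The means tend to infinity. By Chebyshev's inequality, almost every $\theta$ lies in $B_n$ for infinitely many $n\in\cR$.

(c) The phases that are not $\alpha$-Diophantine form a set of dimension zero. Indeed, apart from countably many, they satisfy $\|2\theta+k\alpha\|<|k|^{-\tau}$ infinitely often for every $\tau$, and this condition defines a set of dimension at most $1/\tau$. We may thus ignore \eqref{eq:dio}, and we may assume that $\cR$ is infinite.

List the numbers $2q_n$, $n\in\cR$, in increasing order as $Q_1,Q_2,\ldots$. Then $Q_{i+1}/Q_i\to\infty$. Discarding finitely many terms, we may assume that $Q_{i+1}\geq8Q_i$ for all $i$. On
\[
F=\{\theta:\|Q_i\theta\|\geq1/4\text{ for all }i\},
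\]
we have $\rho_n\leq\sqrt2\,r_n$ for large $n\in\cR$, and so $\mathcal S(\theta)<\infty$.

The $i$th condition defines arcs of length $1/(2Q_i)$, separated by gaps of length $g_i=1/(2Q_i)$. Each arc of level $i-1$ contains at least $d_i=Q_i/(4Q_{i-1})\geq2$ arcs of level $i$. The standard lower bound for such Cantor sets \cite[Example~4.6]{Falconer} gives
\[
\dim_{\rm H}F\geq\liminf_{i\to\infty}\frac{\log(d_2\cdots d_{i-1})}{-\log(d_ig_i)}=\liminf_{i\to\infty}\frac{\log Q_{i-1}-O(i)}{\log(8Q_{i-1})}=1.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S.~Aubry and G.~Andr\'e, Analyticity breaking and Anderson localization in incommensurate lattices, \emph{Ann. Israel Phys. Soc.} 3 (1980), 133--164.

\bibitem{Avila} A.~Avila, Global theory of one-frequency Schr\"odinger operators, \emph{Acta Math.} 215 (2015), 1--54.

\bibitem{AD} A.~Avila and D.~Damanik, Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling, \emph{Invent. Math.} 172 (2008), 439--453.

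\bibitem{AJ} A.~Avila and S.~Jitomirskaya, The Ten Martini Problem, \emph{Ann. of Math.} 170 (2009), 303--342.

\bibitem{AJZ} A.~Avila, S.~Jitomirskaya, and Q.~Zhou, Second phase transition line, \emph{Math. Ann.} 370 (2018), 271--285.

\bibitem{AYZ} A.~Avila, J.~You, and Q.~Zhou, Sharp phase transitions for the almost Mathieu operator, \emph{Duke Math. J.} 166 (2017), 2697--2718.

\bibitem{AS} J.~Avron and B.~Simon, Singular continuous spectrum for a class of almost periodic Jacobi matrices, \emph{Bull. Amer. Math. Soc.} 6 (1982), 81--85.

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, \emph{J. Stat. Phys.} 108 (2002), 1203--1218.

\bibitem{Chambers} W.~G.~Chambers, Linear-network model for magnetic breakdown in two dimensions, \emph{Phys. Rev.} 140 (1965), A135--A143.

\bibitem{DFG} D.~Damanik, J.~Fillman, and P.~Gohlke, Spectral characteristics of Schr\"odinger operators generated by product systems, arXiv:2203.11739.

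\bibitem{Falconer} K.~Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.

\bibitem{Furman} A.~Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 797--815.

\bibitem{Gordon} A.~Ya.~Gordon, The point spectrum of the one-dimensional Schr\"odinger operator, \emph{Uspehi Mat. Nauk} 31 (1976), 257--258.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, Analyse semi-classique pour l'\'equation de Harper II, \emph{M\'em. Soc. Math. France} 40 (1990).

\bibitem{J95} S.~Jitomirskaya, Almost everything about the almost Mathieu operator II, in \emph{XIth International Congress of Mathematical Physics}, International Press, 1995, 373--382.

\bibitem{J99} S.~Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, \emph{Ann. of Math.} 150 (1999), 1159--1175.

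\bibitem{J21} S.~Jitomirskaya, On point spectrum of critical almost Mathieu operators, \emph{Adv. Math.} 392 (2021), 107997.

\bibitem{JK} S.~Jitomirskaya and I.~Kachkovskiy, $L^2$-reducibility and localization for quasiperiodic operators, \emph{Math. Res. Lett.} 23 (2016), 431--444.

\bibitem{JL} S.~Jitomirskaya and W.~Liu, Universal hierarchical structure of quasiperiodic eigenfunctions, \emph{Ann. of Math.} 187 (2018), 721--776.

\bibitem{JS} S.~Jitomirskaya and B.~Simon, Operators with singular continuous spectrum III: Almost periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} 165 (1994), 201--205.

\bibitem{Khinchin} A.~Ya.~Khinchin, \emph{Continued Fractions}, University of Chicago Press, 1964.

\bibitem{LS} Y.~Last and B.~Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, \emph{Invent. Math.} 135 (1999), 329--367.

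\bibitem{Liu} W.~Liu, A doubled Gordon threshold for palindromic quasiperiodic Schr\"odinger operators, arXiv:2607.24188.

\end{thebibliography}

\end{document}
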